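\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumerate,tikz}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\dfn}[1]{\textcolor{blue}{\emph{#1}}}
\DeclareMathOperator{\pro}{Pro}
\DeclareMathOperator{\evac}{Evac}
\DeclareMathOperator{\rot}{Rot}
\DeclareMathOperator{\rev}{Rev}
\DeclareMathOperator{\dep}{dep}
\newcommand{\E}{\mathrm{E}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\So}{\mathrm{S}}
\newcommand{\wrd}[1]{\mathrm{#1}}
\newcommand{\Z}{\mathbb{Z}}

\title{Promotion of Gessel words}
\author{Claude}
\date{Autonomous unpublished manuscript}

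\begin{document}

\begin{abstract}
Gessel words encode the closed walks in the quarter plane with steps $\pm(1,0)$ and $\pm(1,1)$. Their product formula has several proofs, by computer algebra, elliptic functions, or the kernel method, but has lacked a combinatorial explanation. We show that Gessel words have a hidden cyclic symmetry: an analog of Sch\"utzenberger's promotion acts on the words of length $2n\geq 4$ with order $6n$. The proof is a bijection with perfect matchings whose arcs are colored modulo~$3$, or equivalently with colored $\mathfrak{sp}_4$-webs whose internal faces have $4,7,10,\ldots$ sides, under which promotion becomes rotation. A full turn acts as a symmetry of order three. This symmetry and three commutation relations give a short proof of Gessel's formula. We also find a $q$-analog of the formula which counts the fixed points of every power of promotion whose order is at least $5$ and prime to $3$.
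\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Two models stand out among the walks with small steps in the quarter plane~\cite{BMM}, namely those of Kreweras and of Gessel. Both have algebraic generating functions, and in both the closed walks are counted by a product formula which the reflection principle does not explain. Gessel's model has proved to be much the harder one. Its steps are
\[ \E=(1,0),\qquad \W=(-1,0),\qquad \N=(1,1),\qquad \So=(-1,-1). \]
For a word $w$ in these letters, let $p_t(w)=(x_t,y_t)$ be the sum of its first $t$ letters. We call $w$ a \dfn{Gessel walk} if $x_t,y_t\geq 0$ for all $t$, and a \dfn{Gessel word} if in addition it ends at the origin. Around 2001, Gessel conjectured that the number of Gessel words of length $2n$ is
\begin{equation} \label{eq:gessel}
g_n = 16^n\,\frac{(5/6)_n\,(1/2)_n}{(5/3)_n\,(2)_n},
\end{equation}
where $(a)_n\coloneqq a(a+1)\cdots(a+n-1)$. The sequence begins $1,2,11,85,782,8004$.

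Kauers, Koutschan, and Zeilberger~\cite{KKZ} proved~\eqref{eq:gessel} in 2009 by a large computer calculation. Bostan and Kauers~\cite{BK} then showed, also by computer, that the generating function of all Gessel walks is algebraic. Proofs using elliptic functions were given by Bostan, Kurkova, and Raschel~\cite{BKR} and by Budd~\cite{Budd}. Bousquet-M\'elou~\cite{BM} found a proof by the kernel method, and Bernardi, Bousquet-M\'elou, and Raschel~\cite{BBR} solved the model with Tutte's invariants.

On the combinatorial side, far more is known about Kreweras's model. Bernardi~\cite{Bernardi} related Kreweras words to cubic maps. Hopkins and Rubey~\cite{HR} discovered that they carry a cyclic symmetry: promotion of Kreweras words is rotation of $\mathfrak{sl}_3$-webs whose internal faces have $6,10,14,\ldots$ sides. Their theorem is a principal example for Hopkins's heuristic~\cite{Hopkins} that product formulas go together with good dynamics; see~\cite{Adenbaum,HKP} for later work in this direction. We know of no comparable structure for Gessel words. Here we construct one, and we show that it accounts for~\eqref{eq:gessel}.

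Let $w=w_1\cdots w_{2n}$ be a nonempty Gessel word, and let $\iota$ be the least index for which $w_2\cdots w_\iota$ is not a Gessel walk. The \dfn{promotion} of $w$ is
\[ \pro(w)\coloneqq w_2\cdots w_{\iota-1}\;u\;w_{\iota+1}\cdots w_{2n}\;v. \]
Here $(u,v)=(w_1,w_\iota)$, with one exception. If $(w_1,w_\iota)$ is one of the pairs $(\E,\W)$ and $(\N,\So)$, and $x_\iota=0<y_\iota$, then $(u,v)$ is the other pair.

\begin{example} \label{ex:pro}
Underlining the letter in position $\iota$, we have the orbit
\begin{align*}
w&=\wrd{ENW\underline{W}ES}, & \pro(w)&=\wrd{N\underline{W}NESS}, & \pro^2(w)&=\wrd{NNES\underline{S}W},\\
\pro^3(w)&=\wrd{NE\underline{S}NWS}, & \pro^4(w)&=\wrd{ENNWS\underline{S}}, & \pro^5(w)&=\wrd{NNW\underline{S}ES},\\
\pro^6(w)&=\wrd{N\underline{W}EESW}, & \pro^7(w)&=\wrd{NEE\underline{S}WW}, & \pro^8(w)&=\wrd{EENWW\underline{S}},
\end{align*}
and $\pro^9(w)=w$.
\end{example}

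\begin{thm} \label{thm:order}
For $n\geq 2$, promotion permutes the Gessel words of length $2n$ with order exactly $6n$.
\end{thm}

For Kreweras words, a full turn of promotion is the evident symmetry of the quadrant. For Gessel words, the full turn $\pro^{2n}$ has order three, although the model has no evident symmetry of that order. Our main theorem makes this symmetry visible.

An \dfn{arc} is a pair $(i,j)$ of integers with $i<j$. It \dfn{crosses $(k,l)$ from the left} if $i<k<j<l$. An arc of a matching is \dfn{isolated} if it takes part in no crossing.

\begin{definition}
A \dfn{graded matching} is a perfect matching whose arcs are colored by $\Z/3\Z$ so that, whenever $\alpha$ crosses $\beta$ from the left, the color of $\beta$ is the color of $\alpha$ plus~$1$. A \dfn{Gessel matching} is a graded matching with no isolated arc of color $2$.

The \dfn{rotation} $\rot(M)$ of a Gessel matching $M$ of $[2n]=\{1,\ldots,2n\}$ is obtained by moving the arc $(1,j)$ to $(j,2n+1)$, adding $2$ to its color unless it is isolated, and then subtracting $1$ from all positions.
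\end{definition}

\begin{thm} \label{thm:main}
There is an explicit bijection $M\mapsto w_M$ from Gessel matchings of $[2n]$ to Gessel words of length $2n$, and it satisfies $w_{\rot(M)}=\pro(w_M)$. In particular, $\pro^{2n}$ adds $1$ to the color of each non-isolated arc.
\end{thm}

Matchings without three pairwise crossing arcs, drawn as chord diagrams, are Kuperberg's basis webs for $\mathfrak{sp}_4$~\cite{Kuperberg}. We call such a diagram a \dfn{Gessel web} if the number of sides of every internal face is $1$ modulo~$3$.

\begin{thm} \label{thm:webs}
Forgetting colors maps Gessel matchings onto Gessel webs. A Gessel web with $a$ isolated chords and $b$ other connected components has $2^a3^b$ preimages.
\end{thm}

It follows from Theorem~\ref{thm:main} that, once the matchings with an isolated first arc are set aside, exactly one third of the Gessel words begin with $\E$. We deduce~\eqref{eq:gessel} from this fact and three local commutation relations. The formula is of course known, but this proof needs no catalytic variables, complex analysis, or computer, and it traces the thirds in~\eqref{eq:gessel} to the three colors.

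Finally, we count symmetric Gessel words. Define the \dfn{$q$-Gessel number}
\[ g_n(q)\coloneqq\frac{\prod_{j=1}^{2n}(1-q^{3j})(1-q^{3j+2})}{\prod_{j=1}^{n}(1-q^{3j})(1-q^{3j+1})(1-q^{3j+2})(1-q^{3j+3})}. \]

\begin{thm} \label{thm:csp}
Consider Gessel words of length $2n$.
\begin{enumerate}[(a)]
\item Taking the first half of a word is a bijection from the words fixed by $\pro^{3n}$ to all Gessel walks of length $n$.
\item We have $g_n(q)\in\Z[q]$ and $g_n(1)=g_n$. If $d\geq 5$ divides $2n$ and is prime to $3$, then the number of words fixed by $\pro^{6n/d}$ is $g_n(\zeta)$, for any primitive $d$th root of unity $\zeta$.
\end{enumerate}
\end{thm}

Thus, for $n$ prime to $6$, the group $\langle\pro^6\rangle$ and the polynomial $g_n(q)$ satisfy all the fixed-point identities of a \dfn{cyclic sieving phenomenon}~\cite{RSW}.

Section~\ref{sec:toggles} expresses promotion through local involutions. Section~\ref{sec:order} proves Theorems~\ref{thm:order} and~\ref{thm:main}. Section~\ref{sec:evac} treats evacuation and Section~\ref{sec:webs} treats webs. Gessel's formula is derived in Section~\ref{sec:formula} and its $q$-analog in Section~\ref{sec:csp}. We close with some open questions in Section~\ref{sec:future}.

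\section{Promotion and evacuation of Gessel walks} \label{sec:toggles}

Promotion and evacuation of linear extensions are products of involutions~\cite{Stanley09}. The same is true here.

\begin{definition}
Let $w$ be a Gessel walk of length $\ell$ and let $1\leq i<\ell$. If swapping $w_i$ and $w_{i+1}$ gives a Gessel walk, then $\tau_i(w)$ is that walk. If $w_iw_{i+1}$ is $\wrd{EW}$ or $\wrd{NS}$ and $x_{i-1}=0<y_{i-1}$, so that the swap is impossible, then $\tau_i$ replaces this factor by the other one. In all remaining cases $\tau_i(w)=w$.
\end{definition}

Each $\tau_i$ is an involution. It changes only $p_i$, and the new value depends only on $p_{i-1}$, $p_i$, and $p_{i+1}$.

\begin{prop}
On Gessel words of length $2n$ we have $\pro=\tau_{2n-1}\circ\cdots\circ\tau_1$. In particular, promotion is a permutation of these words.
\end{prop}
\begin{proof}
By the choice of $\iota$, the maps $\tau_1,\ldots,\tau_{\iota-2}$ carry the letter $w_1$ to position $\iota-1$. There it cannot be swapped with $w_\iota$, and $\tau_{\iota-1}$ turns $w_1w_\iota$ into $uv$. The letter $v$ is $\W$ or $\So$. Postponing such a letter never takes a walk out of the quadrant, so the remaining involutions carry $v$ to the end.
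\end{proof}

\begin{definition}
\dfn{Evacuation} of Gessel walks of length $\ell$ is
\[ \evac\coloneqq(\tau_1)\circ(\tau_2\circ\tau_1)\circ\cdots\circ(\tau_{\ell-1}\circ\cdots\circ\tau_1). \]
It permutes the walks with any given endpoint. The \dfn{reversal} $\rev(w)$ of a Gessel word $w$ is the same closed walk traversed backwards.
\end{definition}

\begin{lemma} \label{lem:growth}
If $w'$ is the prefix of length $\ell$ of a Gessel word $w$, then
\[ p_t(\evac(w'))=p_t(\pro^{\ell-t}(w)) \qquad\text{for } 0\leq t\leq \ell. \]
\end{lemma}
\begin{proof}
Since the $\tau_i$ are local, induction shows that after the first $k$ bracketed factors of $\evac$ have acted on $w'$, the positions $p_0,\ldots,p_{\ell-k}$ agree with those of $\pro^k(w)$. The later factors do not change $p_{\ell-k}$.
\end{proof}

\section{The order of promotion} \label{sec:order}

We first attach a word to every graded matching. We then prove that this gives a bijection on Gessel matchings, and lastly we compare rotation with promotion.

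An arc $(i,j)$ \dfn{opens} at $i$, \dfn{closes} at $j$, and is \dfn{open at time $t$} if $i\leq t<j$. It \dfn{encloses} $(k,l)$ if $i<k<l<j$. A \dfn{nest} is a set of arcs totally ordered by enclosure. An arc is \dfn{nonzero} if its color is $1$ or $2$.

\begin{definition} \label{def:word}
Let $M$ be a graded matching of $[2n]$, and let $n^c_t$ be the number of arcs of color $c$ open at time $t$. Let $y_t$ be the largest size of a nest of nonzero arcs open at time $t$, and set
\[ x_t\coloneqq n^0_t+(y_t-n^1_t)+(y_t-n^2_t). \]
The word $w_M$ lists the steps of the walk $(x_t,y_t)$, for $0\leq t\leq 2n$.
\end{definition}

Arcs of the same color do not cross, so $y_t\geq n^1_t,n^2_t$, and hence $x_t\geq 0$. An arc of color $0$ opens with the letter $\E$ and closes with $\W$. A nonzero arc opens with $\N$ if $y$ increases there, and with $\W$ otherwise. It closes with $\So$ if $y$ decreases there, and with $\E$ otherwise. So $w_M$ is a Gessel word. The statistic $y_t$ is borrowed from the correspondence between matchings and oscillating tableaux~\cite{Sundaram,CDDSY}, here applied to the nonzero arcs only.

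\begin{example}
The words $w$ and $\pro(w)$ of Example~\ref{ex:pro} come from the following Gessel matching and its rotation.
\begin{center}
\begin{tikzpicture}[scale=0.7]
\foreach \i/\s in {1/E,2/N,3/W,4/W,5/E,6/S} \node[below] at (\i,0) {\s};
\draw[thick] (1,0) arc (180:0:1); \node at (1.5,1.2) {$0$};
\draw[thick] (2,0) arc (180:0:1.5); \node at (3.5,1.8) {$1$};
\draw[thick] (4,0) arc (180:0:1); \node at (5.5,1.2) {$2$};
\begin{scope}[xshift=8cm]
\foreach \i/\s in {1/N,2/W,3/N,4/E,5/S,6/S} \node[below] at (\i,0) {\s};
\draw[thick] (1,0) arc (180:0:1.5); \node at (1.6,1.6) {$1$};
\draw[thick] (2,0) arc (180:0:2); \node at (4,2.3) {$2$};
\draw[thick] (3,0) arc (180:0:1); \node at (4.6,1.2) {$2$};
\end{scope}
\end{tikzpicture}
\end{center}
Adding $1$ to all three colors on the left gives the word $\wrd{NWEESW}=\pro^6(w)$.
\end{example}

The \dfn{mirror} of a graded matching is obtained by reflecting it and negating all colors. It is again graded, and its word is $\rev(w_M)$. Recoloring an isolated arc from $2$ to $1$ does not affect the word.

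The \dfn{depth} $\dep(\alpha)$ of a nonzero arc is the largest size of a nest of nonzero arcs with innermost member $\alpha$. Thus $y_t$ is the largest depth of a nonzero arc open at time $t$, or $0$ if there is none.

\begin{lemma} \label{lem:letters}
The following hold in any graded matching.
\begin{enumerate}[(a)]
\item An arc of color $1$ is enclosed by every nonzero arc that is open just before it opens, so it opens with $\N$. Dually, an arc of color $2$ closes with $\So$.
\item If $\beta$ opens at $i$ with $\W$, then $\beta$ has color $2$ and $y_{i-1}\geq 1$. Moreover, every arc of depth $y_{i-1}$ open at time $i-1$ has color $1$ and crosses $\beta$ from the left.

Dually, if an arc closes at $i$ with $\E$, then it has color $1$, and every arc of depth $y_i$ open at time $i$ has color $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a): only arcs of color $0$ can cross an arc of color $1$ from the left. For (b): we have $1\leq\dep(\beta)\leq y_{i-1}$, so an open arc of depth $y_{i-1}$ cannot enclose $\beta$ and must cross it. The dual statements follow by taking mirrors.
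\end{proof}

Certain short factors of $w_M$ determine the nearby arcs of $M$.

\begin{lemma} \label{lem:factors}
Let $M$ be a graded matching, and consider a factor of $w_M$ starting at position $i$.
\begin{enumerate}[(a)]
\item If it is $\wrd{EW}$, then $(i,i+1)$ is an arc of color $0$.
\item If it is $\wrd{NS}$, then $(i,i+1)$ is a nonzero arc.
\item If it is $\wrd{NW}$, then the arc opening at $i$ has color $1$ and crosses the arc with endpoint $i+1$.
\item If it is $\wrd{NWES}$, then $(i,i+2)$ and $(i+1,i+3)$ are arcs, of colors $1$ and $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a): the $\E$ opens an arc of color $0$ or closes one of color $1$. The $\W$ closes an arc of color $0$ or opens one of color $2$. The two arcs cannot both be nonzero, since Lemma~\ref{lem:letters}(b) would then give two different colors to a deepest arc open at time $i$.

Suppose that $\gamma$ of color $0$ opens at $i$ and $\beta$ of color $2$ opens at $i+1$. Then $\gamma$ encloses $\beta$. By Lemma~\ref{lem:letters}(b), some arc of color $1$ crosses $\beta$ from the left. It therefore crosses $\gamma$ from the left, which the colors forbid. The mirror case is excluded likewise. So both arcs have color $0$, and they coincide because they cannot cross.

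For (b): the arc opening at $i$ has depth $y_i>y_{i+1}$, so it closes at $i+1$.

For (c): let $\alpha$ open at $i$. If an arc of color $0$ closes at $i+1$, then it crosses $\alpha$ from the left, and $\alpha$ has color $1$. If an arc opens at $i+1$, apply Lemma~\ref{lem:letters}(b), noting that $\dep(\alpha)=y_i$.

For (d): by (c) and its mirror, the arc $\alpha$ opening at $i$ has color $1$, and the arc closing at $i+3$ has color $2$. Since $\dep(\alpha)>y_{i+3}$, the arc $\alpha$ closes within the factor. It cannot close with $\W$, so $\alpha=(i,i+2)$. The mirror argument gives the other arc.
\end{proof}

We now invert $M\mapsto w_M$ by local rewriting, in the spirit of the Khovanov--Kuperberg growth algorithm~\cite{KK}.

\begin{prop} \label{prop:bijection}
Every Gessel word is $w_M$ for exactly one Gessel matching $M$.
\end{prop}
\begin{proof}
Let $\mathcal F(w)$ be the set of Gessel matchings with word $w$. We show $\#\mathcal F(w)=1$ by induction on $\sum_t x_t$. The empty word is trivial. We claim that every other Gessel word has one of the factors
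\[ \wrd{EW},\quad \wrd{NS},\quad \wrd{NWES},\quad \wrd{NWW},\quad \wrd{NWS},\quad \wrd{EES},\quad \wrd{NES}. \]
A word without $\So$ has no $\N$ either, and so contains $\wrd{EW}$. Otherwise, consider the prefix before the first $\So$, which contains an $\N$. If it avoids $\wrd{EW}$ and $\wrd{NWW}$, then it is a concatenation of blocks $\E$, $\N$, and $\wrd{NW}$. It then ends in $\N$, $\wrd{NW}$, $\wrd{EE}$, $\wrd{NE}$, or $\wrd{NWE}$, which proves the claim.

Suppose that the factor is $\wrd{EW}$, $\wrd{NS}$, or $\wrd{NWES}$, and delete it to get $w'$. By Lemma~\ref{lem:factors}, every $M\in\mathcal F(w)$ matches the positions of the factor among themselves, with prescribed arcs and colors. These arcs are enclosed by all other arcs open there. So inserting them into any graded matching just inserts the factor into its word. This gives a bijection $\mathcal F(w')\to\mathcal F(w)$.

Since $\#\mathcal F(w)=\#\mathcal F(\rev(w))$, it remains to treat the case where $w_iw_{i+1}=\wrd{NW}$ and $w_{i+2}\in\{\W,\So\}$. Here $x_{i-1}=x_{i+1}\geq 1$, so swapping $w_i$ and $w_{i+1}$ gives a Gessel word $w'$ with smaller $\sum_t x_t$. We show that exchanging the endpoints $i$ and $i+1$ maps each of $\mathcal F(w)$ and $\mathcal F(w')$ into the other, which completes the induction.

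Take $M$ in either set. Let $\alpha$ and $\beta$ be the arcs giving the $\N$ and the $\W$ in these two positions. The $\N$ is followed by $\W$ or $\So$, so $\alpha$ has color $1$ by Lemma~\ref{lem:factors}(b),(c) and the condition on isolated arcs. The exchange affects the relative position of $\alpha$ and $\beta$, and of no other pair.

If $\beta$ has color $0$, then the exchange creates or removes a permitted crossing and changes no depth. Its effect on the word is to swap the two letters, as required.

Otherwise $\beta$ has color $2$ and opens at $i$ or $i+1$. By Lemma~\ref{lem:factors}(c) or Lemma~\ref{lem:letters}(a), $\alpha$ closes before $\beta$. So the exchange passes between the configuration in which $\alpha$ crosses $\beta$ from the left, which is permitted, and the one in which $\beta$ encloses $\alpha$. We claim that
\begin{equation} \label{eq:depth}
\dep(\beta)\leq y_{i-1}.
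\end{equation}
For $M\in\mathcal F(w')$ this holds because $\beta$ opens at $i$ with $\W$. For $M\in\mathcal F(w)$, suppose instead that $\dep(\beta)=y_{i-1}+1=y_{i+1}$. No arc crosses both $\alpha$ and $\beta$ from the left, as their colors differ. Since $w_{i+2}\in\{\W,\So\}$, it follows that at $i+2$ either $\alpha$ closes or an arc of color $2$ opens. In the first case $y$ does not decrease, so $w_{i+2}=\E$. In the second case the new arc is enclosed by $\beta$, so $w_{i+2}=\N$. Both are contradictions, and~\eqref{eq:depth} follows.

The exchange does not change $\dep(\beta)$. By~\eqref{eq:depth} and Lemma~\ref{lem:letters}(a), we have $\dep(\alpha)=y_{i-1}+1$ in both configurations. Hence no depth changes, and again the exchange just swaps the two letters. Finally, $\beta$ still opens with $\W$, so it has not become isolated, and the result is a Gessel matching.
\end{proof}

Rotation preserves the color rule. Indeed, if $(1,j)$ has color $c$, then the arcs crossing it have color $c+1$, and after the move they cross an arc of color $c+2$ from the left. To follow its effect on the word, we need one more lemma.

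\begin{lemma} \label{lem:min}
Let $M$ be a graded matching in which every arc open at time $j$ has color~$1$. Call an arc \emph{new} if it opens after $j$. For $t\geq j$, let $h_t$ be the largest size of a nest of new nonzero arcs open at time $t$. Then
\[ y_t-h_t=\min_{j\leq s\leq t}x_s. \]
\end{lemma}
\begin{proof}
Put $\delta_t\coloneqq y_t-h_t$. From time $j$ on, all open arcs of colors $0$ and $2$ are new. So
\[ x_t-\delta_t=n^0_t+(y_t-n^1_t)+(h_t-n^2_t) \]
is a sum of three nonnegative terms. Call $t$ \emph{tight} if they all vanish. The time $j$ is tight. We claim:
\begin{equation} \label{eq:tight}
\text{if $s,t\geq j$, $|s-t|=1$, and $\delta_s>\delta_t$, then $t$ is tight.}
\end{equation}
Under these hypotheses, the arc open at just one of the times $s,t$ is nonzero. Choose nests $C$ and $D$ realizing $y_s$ and $h_t$. Then $\#C+\#D>y_t+h_s$.

Suppose that some arc $\gamma$, open at both times, lies in $C\cap D$ or has color $0$. Either way $\gamma$ is new. Call an arc of $C\cup D$ \emph{outer} if it equals or encloses $\gamma$, and \emph{inner} otherwise. Outer arcs are open at both times. We check that each inner arc $\beta$ is new and is enclosed by every outer arc. This is clear if $\gamma$ encloses $\beta$. Otherwise $\gamma$ has color $0$ and crosses $\beta$. If $\beta$ is on the left, then it has color $2$, so it is new and cannot cross an outer arc from the left. If $\beta$ is on the right, then it is new and has color $1$, so no outer arc crosses it from the left. In both cases every outer arc encloses $\beta$.

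Consequently, the outer part of $C$ and the inner part of $D$ form a nest open at time $t$. The outer part of $D$ and the inner part of $C$ form a nest of new arcs open at time $s$. This gives $\#C+\#D\leq y_t+h_s$, a contradiction.

Hence $n^0_t=0$ and $C\cap D=\varnothing$. So $y_s+h_t$ is at most the number of nonzero arcs open at $s$ or $t$. If the extra arc is open at $t$, this number is $n^1_t+n^2_t$, and $\delta_s>\delta_t$ forces $y_s=y_t$. If it is open at $s$, the number is $n^1_t+n^2_t+1$, and $y_s=y_t+1$. In both cases $y_t+h_t\leq n^1_t+n^2_t$, which proves~\eqref{eq:tight}.

Next, $\delta$ never increases. If $\delta_{t+1}>\delta_t$, then $h_t=n^2_t$ by~\eqref{eq:tight}. At position $t+1$, either a nonzero arc opens and raises $y$ but not $h$, or one closes and lowers $h$ but not $y$. However, opening an arc of color $1$ raises $h$ by Lemma~\ref{lem:letters}(a), and opening one of color $2$ raises $h$ because $h_t=n^2_t$. Closing an arc of color $2$ lowers $y$, and closing one of color $1$ cannot lower $h$ below $n^2_t$.

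So $\delta$ is weakly decreasing and at most $x$, with equality at time $j$ and just after each decrease. The formula follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bijection is Proposition~\ref{prop:bijection}. Let $w=w_M$, and let $\alpha=(1,j)$ be the first arc of $M$, of color $c$.

If $\alpha$ is isolated, then $w=u\,w'\,v\,w''$, where $w'$ and $w''$ are Gessel words and $uv\in\{\wrd{EW},\wrd{NS}\}$. Both $\pro(w)$ and $w_{\rot(M)}$ then equal $w'\,u\,w''\,v$. Conversely, by Proposition~\ref{prop:bijection}, any word of this form has an isolated first arc. So we may assume that $\alpha$ is not isolated, and that $p_\iota(w)\neq(0,0)$ if $w_\iota=-w_1$. The definition of promotion then gives $u=w_1+w_\iota-v$, where $v=\W$ if $w_1=\N$ and $x_\iota=0$, and $v=\So$ otherwise.

Let $M'$ be $\rot(M)$ placed on the positions $2,\ldots,2n+1$. Write $\alpha'=(j,2n+1)$ for its last arc and $p'_t=(x'_t,y'_t)$, for $1\leq t\leq 2n+1$, for its walk. It suffices to show that
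\begin{equation} \label{eq:carrier}
p'_t=p_t-w_1\quad(1\leq t<\iota),\qquad p'_t=p_t-v\quad(\iota\leq t\leq 2n).
\end{equation}
Recall that $\iota$ is the first $t\geq 1$ for which $p_t-w_1$ lies outside the quadrant.

\emph{Case $c=2$.} Here $w_1=\N$, and the arcs crossing $\alpha$ have color $0$. So $\alpha$, and later $\alpha'$, encloses all other open nonzero arcs. Hence $p'_t=p_t-\N$ for $t<j$, and $p'_t=p_t-\So$ for $t\geq j$. Also $y_j=0<x_j$, so $\iota=j$ and $v=\So$.

\emph{Case $c=0$.} Here $w_1=\E$, and $p'_t=p_t-\E$ for $t<j$. So $\iota$ is the first $t\geq j$ with $x_t=0$. The arcs open at time $j$ in $M$ cross $\alpha$ and have color $1$, so Lemma~\ref{lem:min} applies. The nonzero arc $\alpha'$ encloses exactly the new arcs, so $y'_t=\max(y_t,h_t+1)$ for $t\geq j$. By the lemma, this is $y_t$ for $t<\iota$ and $y_t+1$ for $t\geq\iota$. Accordingly $p'_t$ is $p_t-\E$ or $p_t-\So$, as required.

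\emph{Case $c=1$.} Here $w_1=\N$ and $\alpha'$ has color $0$. Apply the computation of the previous case to the mirror of $M'$, whose rotation is the mirror of $M$. If $k$ is the last time $t\leq 2n$ with $x'_t=0$, we get $p_t=p'_t+\N$ for $t\leq k$, and $p_t=p'_t+\W$ for $t>k$. Since $x'_{k+1}=1$, we have $x_{k+1}=0$. So $\iota=k+1$ and $v=\W$.

This proves~\eqref{eq:carrier}. Finally, $\rot^{2n}$ moves every arc twice, so it adds $4\equiv 1$ to the color of each non-isolated arc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
By Theorem~\ref{thm:main}, $\pro^{2n}$ has order $3$, since some Gessel matching has a crossing. The orbit of $\wrd{EW}(\wrd{NS})^{n-1}$ has size $2n$, so the order of $\pro$ is a multiple of $2n$. It is therefore $6n$.
\end{proof}

\section{Evacuation of Gessel words} \label{sec:evac}

Evacuation differs from reversal exactly by the symmetry of order three.

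\begin{thm} \label{thm:evac}
On Gessel words of length $2n$ we have $\evac=\rev\circ\pro^{4n}$. Thus evacuation reflects the Gessel matching and replaces the color $c$ of each non-isolated arc by $1-c$.
\end{thm}

\begin{example}
For $w=\wrd{ENWWES}$, Example~\ref{ex:pro} gives $\pro^{12}(w)=\wrd{NESNWS}$. This word is its own reversal, so it equals $\evac(w)$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:evac}]
By Lemma~\ref{lem:growth}, $p_t(\evac(w_M))$ is computed from the arcs of $\rot^{2n-t}(M)$ open at time $t$. These are the arcs of $M$ open at time $2n-t$, each moved exactly once, so that $2$ has been added to the non-isolated ones. Simultaneously open arcs form a nest if and only if no two of them cross, and rotation preserves crossings. As $\rot^{4n}$ also adds $2$ to the non-isolated arcs, we get $p_t(\evac(w_M))=p_{2n-t}(\pro^{4n}(w_M))$. For the last sentence, note that $-(c+2)\equiv 1-c$.
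\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}(a)]
Identify a Gessel word $w$ with the pair $(w',w'')$ of first halves of $w$ and $\rev(w)$. These are two arbitrary Gessel walks of length $n$ with a common endpoint. For $t\leq n$, Theorem~\ref{thm:evac} and two uses of Lemma~\ref{lem:growth} give
\[ p_t(\rev\pro^{3n}(w))=p_t(\evac\pro^{-n}(w))=p_t(\pro^{n-t}(w))=p_t(\evac(w')). \]
So the second entry of $\pro^{3n}(w',w'')$ is $\evac(w')$. Since $\pro^{3n}$ is an involution, the first entry is $\evac^{-1}(w'')$. The fixed points are therefore exactly the pairs $(w',\evac(w'))$.
\end{proof}

\section{Webs} \label{sec:webs}

Place $1,\ldots,2n$ counterclockwise on a circle, and draw the arcs of a matching as straight chords. An \dfn{internal face} is a region of the diagram which does not touch the circle. It is a convex polygon.

\begin{proof}[Proof of Theorem~\ref{thm:webs}]
A graded matching has no three pairwise crossing arcs, since the second and third would cross and have the same color. Now fix an uncolored matching with no such triple. When a path in the union of the chords turns from $\alpha$ onto $\beta$, record $+1$ if $\alpha$ opens before $\beta$, and $-1$ otherwise. A grading exists if and only if these numbers sum to $0$ modulo $3$ along every closed path. The sum is additive on cycles, and the boundaries of the internal faces generate all cycles. So it suffices to show that the sum around a face with $k$ sides is $k-4$.

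Go around the face counterclockwise, along chords $\alpha_1,\ldots,\alpha_k$. Orient $\alpha_s$ in the direction of travel, with tail $a_s$ and head $b_s$. Since we turn left at each corner, the points $a_s,a_{s+1},b_s,b_{s+1}$ appear in counterclockwise order. Hence the corner from $\alpha_s$ to $\alpha_{s+1}$ records $-1$ exactly when the gap between $2n$ and $1$ lies in one of the disjoint circular intervals $(a_s,a_{s+1})$ and $(b_s,b_{s+1})$. The forward extensions of the sides of a convex polygon are pairwise disjoint, so the heads go around the circle exactly once. The same holds for the tails. Thus exactly two corners record $-1$, and the sum is $k-4$.

When a grading exists, the color of one chord in each component may be chosen freely and determines the others. In a Gessel matching, an isolated chord has two permitted colors.
\end{proof}

\begin{example}
For $n=3$ there are five Gessel webs with no crossing, six with one, and three with two. They give $5\cdot 8+6\cdot 6+3\cdot 3=85$ words. The condition on faces first matters for $n=5$, where it excludes a pentagon.
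\end{example}

\begin{remark} \label{rem:angles}
Gessel's steps become the four unit vectors in a wedge of angle $\theta=3\pi/4$. Kreweras's steps become three symmetric unit vectors in a wedge of angle $\theta=2\pi/3$. Build the dual of a Gessel web from squares, and the dual of a Kreweras web from equilateral triangles. Then our condition on faces and that of~\cite{HR} say the same thing: every interior vertex has total angle $2\pi+2k\theta$ for some $k\geq 0$. For the Weyl chambers $\theta=\pi/3$ and $\theta=\pi/4$ this condition admits all basis webs, in agreement with the results on promotion in~\cite{PPR} and~\cite{PRW}.
\end{remark}

\section{Gessel's formula} \label{sec:formula}

In this section $g_n$ denotes the number of Gessel words of length $2n$, and we prove~\eqref{eq:gessel}. Let $e_n$ count those words which begin with $\E$, and form the series
\[ G\coloneqq\sum_{n\geq 0}g_nz^{-2n-1},\qquad H\coloneqq\sum_{n\geq 1}e_nz^{-2n}. \]
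We will find two equations relating them. The first comes from the three colors.

\begin{cor} \label{cor:third}
We have $3H=zG-1+G^2$.
\end{cor}
\begin{proof}
The word $w_M$ begins with $\E$ if and only if the first arc of $M$ has color $0$. Put $c_n\coloneqq\sum_{i+j=n-1}g_ig_j$. The first arc is isolated in $2c_n$ Gessel matchings, and it has color $0$ in half of these. Adding $1$ to the colors of the non-isolated arcs shows that it has color $0$ in a third of the others. So $3e_n=3c_n+(g_n-2c_n)=g_n+c_n$.
\end{proof}

The second comes from commutation relations. This use of commutators is in the spirit of Stanley's differential posets~\cite{Stanley88} and of Aomoto's proof of the Selberg integral~\cite{Aomoto}.

Change coordinates to $(a,b)=(x-y,y+1)$. The steps become $(\pm1,0)$ and $(0,\pm1)$, and the quadrant becomes $U=U_1\cap U_2\subset\Z^2$, where
\[ U_1=\{b\geq 1\},\qquad U_2=\{a+b\geq 1\}. \]
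Walks start at $o=(0,1)$, and an initial $\E$ leads to $e=(1,1)$. We identify points with standard basis vectors, and define three symmetric matrices indexed by $U$:
\begin{itemize}
\item $X$ is the adjacency matrix for the steps $(\pm1,0)$ and $(0,\pm1)$;
\item $Y$ is the adjacency matrix for the steps $(\pm1,\pm1)$, with a diagonal entry $-1$ added at each point with $a+b=1$;
\item $\Lambda$ is diagonal, with entry $(a^2+b^2-1)/2$ at $(a,b)$.
\end{itemize}

\begin{lemma} \label{lem:comm}
We have
\begin{align}
[Y,X]&=e\,o^{T}-o\,e^{T}, \label{eq:c1}\\
[[\Lambda,X],X]&=X^2-2Y-8, \label{eq:c2}\\
[[\Lambda,Y],X]&=YX-4X+o\,e^{T}. \label{eq:c3}
\end{align}
\end{lemma}
\begin{proof}
First work on all of $\Z^2$, with no diagonal entries in $Y$. The translations $T_u$ commute and satisfy $[[\Lambda,T_u],T_v]=(u\cdot v)\,T_{u+v}$. Summing over the steps gives the three identities without the terms involving $o$ and $e$.

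The matrices on $\Z^2$ commute with the reflections in the lines $b=0$ and $a+b=0$. Restrict them to the vectors which are antisymmetric under one of these reflections. The first reflection gives the plain adjacency matrices on $U_1$. The second gives those on $U_2$, with the entries $-1$ in $Y$, because $(a-1,b-1)$ is the mirror image of $(a,b)$ when $a+b=1$. So the same identities hold on $U_1$ and on $U_2$.

Now consider an entry $(p,q)$ of one of the identities on $U$. Apart from entries of $X$, $Y$, and the identity matrix, it involves only two-step paths $p,r,q$ with at least one step of type $X$. If $p$ or $q$ has $b\geq 2$, the computation is the same as on $U_2$. If both have $b=1$ and neither is $o$, it is the same as on $U_1$. This leaves the entries between $o$ and one of $o$, $e$, $(2,1)$. We have
\begin{align*}
Xo&=e+(0,2), & Xe&=o+(2,1)+(1,2),\\
Yo&=-o+(1,2)+(-1,2), & Ye&=(0,2)+(2,2),
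\end{align*}
where the sums are formal. By parity, only the entries $(e,o)$ and $(o,e)$ matter in~\eqref{eq:c1} and~\eqref{eq:c3}. At these, both sides of~\eqref{eq:c1} equal $1$ and $-1$ respectively, and both sides of~\eqref{eq:c3} equal $-3$. Both sides of~\eqref{eq:c2} are symmetric, and equal $-4$ at $(o,o)$, $0$ at $(e,o)$, and $1$ at $((2,1),o)$.
\end{proof}

\begin{prop} \label{prop:ode}
With primes denoting $d/dz$, we have
\[ z(z^2-16)G''-(z^2+8)G'+zG-4+2(z+2G)H'-4(1+2G')H=0. \]
\end{prop}
\begin{proof}
Let $R\coloneqq\sum_{k\geq 0}X^kz^{-k-1}$, so that $G=o^TRo$ and $H=o^TRe$. Put $L\coloneqq o^TRYo$ and $K\coloneqq o^TRYRo$. We use the relations
\[ XR=zR-1,\qquad R^2=-R',\qquad R[B,X]R=[B,R]. \]
For antisymmetric $B$, the last one gives $o^TR[B,X]Ro=-2(Bo)^TRo$.

Take $B=[\Lambda,X]$, for which $2Bo=3Xo-2e$, and use~\eqref{eq:c2}. Then take $B=[\Lambda,Y]$, for which $Bo=2Yo+2o$, and use~\eqref{eq:c3}. The results are
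\begin{align}
2K&=(8-z^2)G'+zG-2-2H, \label{eq:A}\\
-3L&=zK+4zG'+8G+GH. \label{eq:B}
\end{align}
Also $RYR=R^2Y+R^2[Y,X]R$, so~\eqref{eq:c1} gives $K=-L'+G'H-GH'$. Eliminating $L$ with~\eqref{eq:B}, we get
\[ 2K-zK'=4zG''+12G'+4G'H-2GH'. \]
Substituting~\eqref{eq:A} gives the stated equation.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:gessel}]
Substitute Corollary~\ref{cor:third} into Proposition~\ref{prop:ode}. The nonlinear terms cancel:
\[ 3\bigl(2(z+2G)H'-4(1+2G')H\bigr)=2(z^2+4)G'-2zG+4. \]
What remains is the linear equation
\[ 3z(z^2-16)G''-(z^2+16)G'+zG=8. \]
For $n\geq 1$, its coefficient of $z^{-2n}$ says that
\begin{equation} \label{eq:rec}
(n+1)(3n+2)\,g_n=4(2n-1)(6n-1)\,g_{n-1}.
\end{equation}
Since $g_0=1$, this is~\eqref{eq:gessel}.
\end{proof}

\section{Cyclic sieving} \label{sec:csp}

We now prove Theorem~\ref{thm:csp}(b). The plan is to show that, for $n=dm$, both sides depend only on $m$ and on $d$ modulo $3$. We then compare them modulo large primes.

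\begin{lemma} \label{lem:poly}
We have $g_n(q)\in\Z[q]$ and $g_n(1)=g_n$. Let $d\geq 5$ divide $2n$ and be prime to $3$, and let $\zeta$ be a primitive $d$th root of unity. If $d\nmid n$, then $g_n(\zeta)=0$. If $n=dm$, then
\[ g_n(\zeta)=4^m\binom{2m}{m}\cdot
\begin{cases} (5/6)_m/(2/3)_m &\text{if } d\equiv 1\pmod 3,\\ (1/6)_m/(1/3)_m &\text{if } d\equiv 2\pmod 3.\end{cases} \]
\end{lemma}
\begin{proof}
The value at $q=1$ follows from $(2a)_{2n}=4^n(a)_n(a+\frac12)_n$. We next compute the order of vanishing at a primitive $d$th root of unity, for any $d\geq 2$. If $3\mid d$, the only relevant factors form a $q$-Catalan polynomial in $q^3$, so there is no pole. Otherwise the order depends only on $n$ modulo $d$, and for $0\leq n<d$ it is
\[ \lfloor 2n/d\rfloor+\#\{n<j\leq 2n: d\mid 3j+2\}-\#\{1\leq j\leq n: d\mid 3j+1\}-\lfloor (n+1)/d\rfloor. \]

If $d=3k+1$, the third term is $1$ when $n\geq k$, and the fourth is $1$ when $n=3k$; otherwise they vanish. They are offset by $j=2k$ when $k\leq n<2k$, by the first term when $n\geq 2k$, and additionally by $j=5k+1$ when $n=3k$.

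If $d=3k+2$, the third term is $1$ when $n\geq 2k+1$, and is then offset by the first. The fourth is $1$ when $n=3k+1$, and is offset by $j=4k+2$.

So $g_n(q)$ is a product of cyclotomic polynomials. The same counts give a positive order when $n\equiv d/2$ and $d\geq 8$, which is the case $d\nmid n$ of the lemma.

Finally let $n=dm$. The exponents in the numerator, and those in the denominator, take each residue modulo $d$ exactly $4m$ times. So the nonvanishing factors cancel at $\zeta$, and the vanishing ones contribute the ratio of their exponents. This ratio is
\[ \binom{2m}{m}\frac{(s/3)_{2m}}{(1/3)_m\,(2/3)_m}, \]
with $s=2$ if $d\equiv 1$ and $s=1$ if $d\equiv 2$. It simplifies as stated.
\end{proof}

For $\varepsilon\in\{1,2\}$, let $P^\varepsilon_m$ be the number of Gessel matchings of $\Z$ whose arcs are permuted by the translation $i\mapsto i+2m$, in such a way that it adds $\varepsilon$ to the colors of the non-isolated arcs and preserves the other colors.

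\begin{lemma} \label{lem:cover}
Let $d\geq 5$ divide $2n$ and be prime to $3$. If $d\nmid n$, then $\pro^{6n/d}$ has no fixed points. If $n=dm$, it has $P^\varepsilon_m$ fixed points, where $\varepsilon\equiv d\pmod 3$.
\end{lemma}
\begin{proof}
Put $r\coloneqq 2n/d$, and let $M$ be fixed by $\rot^{3r}$. As $3\nmid d$, its chord diagram is invariant under rotation by $r$. It has no diameter, since the rotations of a diameter would include three pairwise crossing chords. A chord with endpoints congruent modulo $r$ is fixed by a nontrivial rotation, and so would be a diameter. Hence $M$ pairs off the residues modulo $r$, and $r=2m$ is even.

Lift each chord along its shorter side to arcs $(a,b)$ in $\Z$ with $b-a<n$. If the chord is not isolated and has color $c$, give $(a,b)$ the color
\[ c+2\Bigl\lfloor\frac{a-1}{2n}\Bigr\rfloor+2\Bigl\lfloor\frac{b-1}{2n}\Bigr\rfloor. \]
Lifts of isolated chords keep their colors. With this convention $\rot$ becomes translation by $-1$, and translation by $2n$ adds $1$ to the non-isolated arcs. Two chords cross if and only if some of their lifts do, and a crossing pair of lifts can be translated into $[2n]$. So the lift obeys the color rule if and only if $M$ does.

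Let $T$ be translation by $2m$. Then $M$ is fixed if and only if $T^3$ preserves colors. Since $d\equiv\pm1\pmod 3$, the statement that $T^3$ adds $0$ and $T^d$ adds $1$ is equivalent to the statement that $T$ adds $\varepsilon$. Likewise, $T^3$ and $T^d$ preserve the colors of isolated arcs if and only if $T$ does.

Conversely, in a matching counted by $P^\varepsilon_m$, every arc has length at most $4m<n$, since otherwise three of its translates would cross pairwise. So the matching is the lift of a unique fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}(b)]
By the two lemmas, only the case $n=dm$ remains. Write $F^\varepsilon_m$ for the value in Lemma~\ref{lem:poly}, where $\varepsilon\equiv d$. It is a rational algebraic integer, hence an integer.

Let $p\geq 5$ be any prime with $p\equiv\varepsilon\pmod 3$. On words of length $2pm$, the orbits of $\pro^{6m}$ have size $1$ or $p$. So $P^\varepsilon_m\equiv g_{pm}\pmod p$ by Lemma~\ref{lem:cover}. On the other hand, the $p$th cyclotomic polynomial divides $g_{pm}(q)-F^\varepsilon_m$ in $\Z[q]$. Setting $q=1$ gives $F^\varepsilon_m\equiv g_{pm}\pmod p$. There are infinitely many such primes, so $P^\varepsilon_m=F^\varepsilon_m$.
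\end{proof}

\begin{example}
Take $n=d=7$. Two symmetric webs consist of seven isolated chords, and each has two invariant colorings. Two more consist of seven chords around a heptagon, and each has three. This gives $10=4\cdot 2\cdot\frac{5/6}{2/3}$ fixed points. For $n=d=5$ the pentagon is forbidden, leaving $4=4\cdot2\cdot\frac{1/6}{1/3}$.
\end{example}

\section{Future directions} \label{sec:future}

\subsection{Other wedges}
Remark~\ref{rem:angles} suggests that Kreweras and Gessel words are two cases of one correspondence, between closed walks in a wedge of angle $\theta$ and flat disks with cone angles $2\pi+2k\theta$. These two wedges are supplementary to the Weyl chambers of types $A_2$ and $C_2$. The next case to examine is $G_2$, with $\theta=5\pi/6$, where one would expect a hidden symmetry of order five.

\subsection{The $q$-Gessel numbers}
We expect Theorem~\ref{thm:csp}(b) to hold for $d=2$ and $d=4$ as well. For these orders a symmetric web can have diameters, so our argument does not cover them. By Theorem~\ref{thm:csp}(a), the case $d=2$ says that $g_n(-1)$ counts all Gessel walks of length $n$. We also do not know whether $g_n(q)$ always has nonnegative coefficients, or whether it is a graded character.

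\subsection{A bijection for the recurrence}
Our proof of~\eqref{eq:gessel} is bijective as far as Corollary~\ref{cor:third}, and algebraic after that. It would be interesting to prove~\eqref{eq:rec} directly, by inserting a chord into a Gessel web.

\end{document}
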